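\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem,booktabs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\E}{\mathbb E}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rd}{read}
\DeclareMathOperator{\one}{one}
\DeclareMathOperator{\poly}{poly}
\newcommand{\F}{\mathbb F}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\ind}{\mathbf 1}

\title{Strong Inapproximability for Coloring 3-Uniform Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

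\begin{abstract}
We prove that a $3$-colorable $3$-uniform hypergraph on $N$ vertices cannot be
colored with $2^{(\log N)^{1/3-\epsilon}}$ colors in polynomial time, unless NP
has quasi-polynomial time algorithms. For $8$-colorable $3$-uniform hypergraphs
the exponent improves to $2/3-\epsilon$. Earlier results for $3$-uniform
hypergraphs of any constant chromatic number ruled out only polylogarithmically
many colors.

\smallskip
The proof starts from the promise rank problem of Guruswami, Ren and Tang. It
turns a rank gap of $1$ vs.\ $k$ into a chromatic gap of $3$ vs.\ $2^{\Omega(k)}$,
with the cap set theorem taking the place of the multilayered PCPs used in
earlier reductions.
\end{abstract}

\tableofcontents

\section{Introduction}

A hypergraph is $c$-colorable if its vertices can be given $c$ colors so that no
edge is monochromatic. Suppose a $3$-uniform hypergraph on $N$ vertices is
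promised to be $c$-colorable for a small constant $c$. We ask how many colors an
efficient algorithm must use on it. Even for $c=2$, the known algorithms use
$N^{\Omega(1)}$ colors \cite{KNS01}.

For larger edges, the strongest lower bounds come from rank gaps. Following
\cite{GHS02,DG15,GHHSV17}, Khot and Saket \cite{KS17} proved that it is
quasi-NP-hard to color $2$-colorable $12$-uniform hypergraphs with
$2^{(\log N)^{\Omega(1)}}$ colors. The labels in their reduction are matrices.
Honest labels have rank one, and soundness holds against all labels of low rank.
Varma \cite{Var15} lowered the edge size to $8$, and to $4$ for $4$-colorable
hypergraphs. Huang \cite{Hua15} raised the exponent to $1/10-o(1)$. Recently,
Guruswami, Ren and Tang \cite{GRT26} isolated the underlying \emph{promise rank
problem}, which asks whether a linear space of matrices contains a matrix of
rank one or has no nonzero matrix of rank at most $k$. They proved it hard for
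large $k$.

None of this progress has reached edges of size three. There, the first bounds
were powers of $\log\log N$, due to Khot \cite{Kho02} for $c=3$ and to Dinur,
Regev and Smyth \cite{DRS05} for $c=2$. Guruswami, Harsha, H\aa stad, Srinivasan
and Varma \cite{GHHSV17} obtained $(\log N)^{\Omega(1/\log\log\log N)}$ for
$c=3$. Bhangale, Krishna Priya and Rubin-Toles \cite{BKR26} recently obtained
$(\log N)^{1/8}$ for $c=2$, and $(\log N)^{1/4}$ under randomized reductions.
For $3$-colorable graphs, hardness for every constant number of colors is itself
a recent result \cite{Ope26}. To our knowledge, no super-polylogarithmic bound
was known for $3$-uniform hypergraphs, for any constant $c$.

These reductions share an obstacle. An edge of size four can give two vertices
to each side of a two-prover game. An edge of size three treats the sides
unequally, and coloring each vertex by its side then defeats the reduction. The
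standard remedy is a multilayered PCP \cite{DGKR05} with more layers than there
are colors. Its size is exponential in the number of layers, which confines the
method to polylogarithmically many colors.

We remove this obstacle and obtain an exponentially stronger bound.

\begin{theorem}\label{thm:main}
Given a $3$-uniform hypergraph $H$ on $N$ vertices, no polynomial-time algorithm
can tell apart the cases
\begin{itemize}[itemsep=0pt]
\item (YES) $H$ is $3$-colorable,
\item (NO) every independent set of $H$ has fewer than $N/\gamma$ vertices, so
that $H$ is not $\gamma$-colorable,
\end{itemize}
in each of these regimes:
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item $\gamma=2^{(\log N)^{1/3-\epsilon}}$ for any fixed $\epsilon>0$, if
$\mathsf{NP}\nsubseteq\mathsf{DTIME}(2^{\log^{O(1)}n})$;
\item $\gamma=2^{(\log N)^{1/3}/(\log\log N)^{9}}$, if
$\mathsf{NP}\nsubseteq\bigcap_{\delta>0}\mathsf{DTIME}(2^{n^\delta})$.
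\end{enumerate}
\end{theorem}

The reduction is given in Section~\ref{sec:three}. It encodes a promise rank
instance over $\F_3$ as a two-prover game with linear constraints. It then uses
the cap set theorem \cite{CLP17,EG17} to find, inside any large set, three
vertices that play the three roles of a test for that game.

\medskip
Section~\ref{sec:eight} gives a second reduction, over $\F_2$. It needs eight
colors in the YES case, but it avoids the cap set theorem and doubles the
exponent.

\begin{theorem}\label{thm:main8}
Given a $3$-uniform hypergraph $H$ on $N$ vertices, no polynomial-time algorithm
can tell apart the cases
\begin{itemize}[itemsep=0pt]
\item (YES) $H$ is $8$-colorable,
\item (NO) every independent set of $H$ has fewer than $N/\gamma$ vertices,
\end{itemize}
in each of these regimes:
\begin{enumerate}[label=\textup{(\alph*)},itemsep=0pt]
\item $\gamma=2^{(\log N)^{2/3-\epsilon}}$ for any fixed $\epsilon>0$, if
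$\mathsf{NP}\nsubseteq\mathsf{DTIME}(2^{\log^{O(1)}n})$;
\item $\gamma=2^{(\log N)^{2/3}/(\log\log N)^{9}}$, if
$\mathsf{NP}\nsubseteq\bigcap_{\delta>0}\mathsf{DTIME}(2^{n^\delta})$.
\end{enumerate}
\end{theorem}

Both exponents exceed the exponent $1/10$ that Huang obtained for $2$-colorable
hypergraphs with edges of size eight.

\subsection{Proof overview}

Both reductions pass through a two-prover game whose labels form vector spaces
and whose constraints are linear. The right prover holds a polynomial encoding
of a matrix $X$ from the promise rank instance. The left prover reports a few
linear functions of $X$. The game has soundness error $2^{-\Omega(k)}$, and it is
built from standard tools: sum-check, curves and the low-degree test.

The main ingredient is the way we test this game with three bits. For a
constraint between a left question $w$ and a right question $x$, let $f$ and $f'$
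be random linear functionals on the two label spaces. We query a \emph{center}
$A_{w,x}(f,f')$, which sees both questions, and two \emph{leaves} $B_w(f+g)$ and
$C_x(f'+g')$, which see one question each. The \emph{shift} $(g,g')$ is chosen so
that $g+g'$ is nonzero on honest labels.

\begin{lemma}[Informal; see Lemmas~\ref{lem:count} and~\ref{lem:test}]
In the NO case, suppose that $A_{w,x}(f,f')=B_w(f)=C_x(f')=1$ holds with
probability at least $2^{-ck}$, for a small constant $c>0$. Then
$A_{w,x}(f,f')=B_w(f+g)=C_x(f'+g')=1$ for some choice of $w,x,f,f'$ and some
shift.
\end{lemma}

The center may know everything, because it is eliminated by the Cauchy--Schwarz
inequality. The labels are decoded from the Fourier coefficients of the leaves
alone, in the manner of H\aa stad \cite{Has01}. What remains is to make sure that
a single color class contains centers as well as both kinds of leaves. The two
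reductions do this differently.

\paragraph{The three-color reduction.}
Over $\F_3$ we take $g+g'=1+L^2$ for a random linear form $L$. This is the
additive noise of \cite{GHHSV17}. It never vanishes on honest labels, and it damps
a label of rank $\rho$ by $3^{-\rho/2}$. Here we need the homogeneous form of the
rank gap from \cite{GRT26}, which excludes \emph{every} nonzero matrix of low
rank.

A vertex is a formal sum $\sum_{j=1}^k(c_jf_j+c_j'f_j')$ over $k$ independent
constraints, with coefficients in $\F_3$. Its honest color is the value of the
sum. A zero coefficient erases the corresponding question from the vertex. So in
slot $j$ a vertex acts as a center if $(c_j,c_j')=(1,1)$, and as a leaf if
$(c_j,c_j')$ is $(-1,0)$ or $(0,-1)$. These three points form a line in $\F_3^2$.
By the cap set theorem, the coefficient vectors of a set of density $\delta$
contain a $\delta^{O(1)}$ fraction of all lines in $\F_3^{2k}$. Most of these
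lines show the desired pattern in some slot, and we run the test in that slot.
Thus $k$ slots handle $2^{\Omega(k)}$ colors, where a layered construction would
need $2^{\Omega(k)}$ layers.

\paragraph{The eight-color reduction.}
Here a vertex is a single pair $(f,f')$, and its color records the left and right
values separately. Every vertex can then serve in all three roles, so one slot
suffices. We also shrink the left labels. If $X$ has rank one, then for each
vector $a$ the product $Xa$ takes one of two values, and each alternative is a
linear condition on $X$. If $X$ has rank $k$, both alternatives fail for all but
about a $2^{-k}$ fraction of $a$. So the left prover only has to report a
fingerprint of $Xa$ for one $a$, and not a whole $k\times k$ submatrix. Balancing
the lengths of questions and answers gives $\log N\approx k^{3/2}$.

\section{Preliminaries}

Logarithms are in base $2$. Throughout, $p\in\{2,3\}$, the field $\F$ has
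$p^\lambda$ elements, and $\Tr:\F\to\F_p$ is the trace. For a vector $z$ over
$\F$, we write $z^{(q)}$ for its coordinatewise $q$-th power. We use the
Schwartz--Zippel lemma without comment.

We describe a hypergraph by listing triples of vertices, which need not be
distinct. Its edges are the $3$-element sets that contain all entries of some
listed triple. A coloring with no monochromatic listed triple is then proper. An
independent set with at least three vertices contains no listed triple.

Let $V^\vee$ be the dual of an $\F_p$-vector space $V$, and let
$\omega=e^{2\pi i/p}$. Every $B:V^\vee\to\{0,1\}$ has a Fourier expansion
\[
B(f)=\sum_{\alpha\in V}\widehat B(\alpha)\,\omega^{f(\alpha)},
\qquad\text{with}\qquad \sum_\alpha|\widehat B(\alpha)|^2\le1 .
\]
To \emph{sample from $B$} means to choose $\alpha$ with probability
$|\widehat B(\alpha)|^2$, giving any leftover probability to $\alpha=0$.

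Matrices have $M=2^m$ rows and columns, indexed by $\{0,1\}^m$. For $z\in\F^m$,
let $u(z)\in\F^M$ have entries $u(z)_b=\prod_{j:b_j=1}z_j\prod_{j:b_j=0}(1-z_j)$.
Then $u_0:=u(\mathbf 0)$ is a standard basis vector. For $y\neq0$, the polynomial
$\langle y,u(z)\rangle$ is nonzero and has degree at most $m$. The multilinear
extension of $X\in\F_p^{M\times M}$ is
\[
F_X(z,z')=u(z)^\top X\,u(z').
\]
For $\mu\in\F$, applying the trace entrywise gives a vector
\begin{equation}\label{eq:trace}
a(\mu,z):=\Tr\bigl(\mu\,u(z)\bigr)=\sum_{i<\lambda}\mu^{p^i}u\bigl(z^{(p^i)}\bigr)
\in\F_p^M .
\end{equation}
This is a version of the small-bias construction of \cite{AGHP92}. The set
$U_z:=\{a(\mu,z):\mu\in\F\}$ is a subspace of $\F_p^M$, and $u_0\in U_{\mathbf 0}$.

A \emph{query of width $\kappa$} is a map $X\mapsto\sum_{j=1}^\kappa c_jF_X(y_j)$,
where $c_j\in\F$ and $y_j\in\F^{2m}$. A \emph{request} $Q$ is a list of $r$
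queries, and $Q(X)\in\F^r$ is the list of their values.

A \emph{linear game} has left questions $w$, right questions $x$, and a multiset
$E$ of constraints $e=(w,x)$. The labels of $w$ form a subspace $V_w$ of a fixed
$\F_p$-vector space $V$. The labels of $x$ are the elements of $\F$. Each
constraint has an $\F_p$-linear map $\pi_e:V_w\to\F$, and a labeling
$(\alpha_w),(\beta_x)$ \emph{satisfies} $e$ if $\pi_e(\alpha_w)=\beta_x$.

\section{A $2^{\widetilde O(k^3)}$ Construction with Three Colors}\label{sec:three}

This section establishes the following reduction.

\begin{theorem}\label{thm:three}
There is a constant $c>0$ such that, for all large $n$ and all $k\ge\log^2n$, a
\textup{\textsc{3Sat}} instance of size $n$ can be mapped deterministically, in
time $\poly(N)$, to a $3$-uniform hypergraph $H$ on $N$ vertices, where
\[
k\le\log N\le k^3\cdot O(\log n\log^2k)^3 ,
\]
with these properties:
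\begin{itemize}[itemsep=0pt]
\item (YES) if the instance is satisfiable, $H$ is $3$-colorable;
\item (NO) otherwise, every independent set of $H$ has at most $2^{-ck}N$
vertices.
\end{itemize}
\end{theorem}

There are four steps.
\begin{enumerate}[itemsep=0pt]
\item We reduce \textsc{3Sat} to a promise rank instance $\Lcal$ over $\F_3$.
\item We build a linear game in which the left prover must answer requests
according to a short list of matrices in $\Lcal$.
\item We define the shifts and analyze the test with one center and two leaves.
\item We add up $k$ slots, so that every large set of vertices contains all three
roles.
\end{enumerate}
They occupy Subsections~\ref{sub:rank}--\ref{sub:slots}. The objects involved are
listed in Table~\ref{tab}.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Object & Meaning & Honest value\\
\midrule
$X$ & matrix in $\Lcal$ & $vv^\top$\\
$\alpha_w,\ \beta_x$ & left and right labels & parts of an encoding of $X$\\
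$(g,g')$ & shift & $g(\alpha_w)+g'(\beta_x)\in\{1,2\}$\\
$[\mathsf v]$ & formal sum of a vertex $\mathsf v$ & the color of $\mathsf v$\\
\bottomrule
\end{tabular}
\caption{The objects used in the three-color reduction.}\label{tab}
\end{table}

\subsection{Reducing from \textsc{3Sat} to a rank gap}\label{sub:rank}

The faster reduction of \cite{GRT26} is specific to characteristic two, and their
reduction for other fields has size $n^{O(k)}$, which is too large for us. We
therefore apply their pseudo-moment subspace and their permutation-submatrix
argument to Label Cover.

\begin{lemma}[Rank gap]\label{lem:rank}
For $k\ge2$ there is a deterministic $n^{O(\log^2k)}$-time reduction from
\textup{\textsc{3Sat}} to a linear space $\Lcal$ of symmetric $M\times M$ matrices
over $\F_p$, where $M=2^m$ and $m=O(\log n\log^2k)$, such that:
\begin{itemize}[itemsep=0pt]
\item (YES) if the instance is satisfiable, $\Lcal$ contains a matrix $vv^\top$
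with $\langle v,u_0\rangle=1$;
\item (NO) otherwise, every nonzero matrix in $\Lcal$ has rank greater than $k$.
\end{itemize}
\end{lemma}

\begin{proof}
The PCP theorem and parallel repetition \cite{AS98,ALMSS98,Raz98} give, in time
$n^{O(\log k)}$, a bipartite Label Cover instance with a projection $\pi_{st}$ on
each edge $(s,t)$. In the YES case some labeling satisfies all edges. In the NO
case every labeling satisfies less than a $1/k$ fraction of them. Take a Boolean
variable $x_{s,\sigma}$ for each vertex $s$ and label $\sigma$, and the equations
\begin{equation}\label{eq:lc}
\sum_\sigma x_{s,\sigma}=1,\qquad
x_{s,\sigma}x_{s,\sigma'}=0\ \ (\sigma\ne\sigma'),\qquad
\sum_{\sigma:\,\pi_{st}(\sigma)=\tau}x_{s,\sigma}=x_{t,\tau}.
\end{equation}
Put $d=2\lceil\log k\rceil+2$, and work with squarefree monomials $x^S$, so that
$x^Sx^T=x^{S\cup T}$. Consider the linear functionals $y$ on polynomials of degree
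at most $2d$ such that $y(x^Wq)=0$ for each equation $q=0$ in \eqref{eq:lc} and
each $|W|\le2d-2$. Let $\Lcal$ consist of their matrices
$(y(x^{S\cup T}))_{|S|,|T|\le d}$. Pad with zero rows and columns to a power of
two, and give the empty set the index $\mathbf 0$. In the YES case, evaluation at
a solution of \eqref{eq:lc} gives the required $vv^\top$.

Now suppose that some $y\ne0$ has a matrix of rank at most $k$. Choose $R$ of
minimum size $h$ with $y(x^R)\ne0$. Restrict to the rows indexed by
$\lfloor h/2\rfloor$-subsets of $R$ and the columns indexed by
$\lceil h/2\rceil$-subsets of $R$. By minimality, an entry is nonzero exactly when
its row and column are complementary in $R$. Hence
$k\ge\binom h{\lfloor h/2\rfloor}\ge2^{\lfloor h/2\rfloor}$, and so $h\le d-1$.

Let $L_s=\{\sigma:y(x^Rx_{s,\sigma})\ne0\}$. By the first equation in
\eqref{eq:lc}, $L_s$ is nonempty. By the second, the rows $x^Rx_{s,\sigma}$ and
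columns $x_{s,\sigma'}$ form a diagonal matrix, so $|L_s|\le k$. By the third,
every $\tau\in L_t$ has a preimage under $\pi_{st}$ in $L_s$. Choosing labels at
random from these lists satisfies each edge with probability at least $1/k$. So
we are in the YES case.
\end{proof}

\subsection{Reading the matrix through a linear game}\label{sub:game}

We need the line-point test \cite{AS03,HKSS24} in the following list form. It is
derived in Appendix~\ref{app:lemmas}.

\begin{lemma}[Low-degree test]\label{lem:ldt}
There is a constant $C_0$ such that the following holds whenever $d\ge1$,
$0<\delta\le1/2$ and $|\F|\ge(d/\delta)^{C_0}$. For every $\beta:\F^\ell\to\F$
there is a list $\Gcal$ of at most $8/\delta$ polynomials of degree at most $d$
such that, for every family $(P_{b,h})$ of univariate polynomials of degree at
most $d$,
\[
\Pr_{b,h,s}\bigl[P_{b,h}(s)=\beta(b+sh)\notin\{G(b+sh):G\in\Gcal\}\bigr]\le\delta .
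\]
Here $b\in\F^\ell$, $h\in\F^\ell\setminus\{0\}$ and $s\in\F$ are uniform.
\end{lemma}

The next lemma is a linear version of a decodable PCP \cite{DH13}. Its proof
combines sum-check \cite{LFKN92} with aggregation through curves
\cite{ALMSS98,DFKRS11}. We give it in full because we need both linearity and the
stated sizes.

\begin{lemma}[Reading a matrix]\label{lem:read}
There is a constant $C$ with the following property. Let
$\Lcal\subseteq\F_p^{M\times M}$ be a subspace, and let $\Qcal$ be an indexed
family of requests, each with $r$ queries of width $\kappa$. Let $0<\eta\le1/2$
and $|\F|\ge((r+\kappa+m)/\eta)^C$. One can construct, in time $\poly(|E|)$, a
linear game with
\[
|E|=|\Qcal|\cdot|\F|^{\Theta(\kappa m)},\qquad |V|=|\F|^{O((r+\kappa+m)m^3)} .
\]
Each left question $w$ carries a request $Q_w$ and a linear map
$\rd_w:V_w\to Q_w(\Lcal)$. For a uniform constraint, $Q_w$ is uniform in $\Qcal$.
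Moreover:
\begin{enumerate}[label=\textup{(\roman*)},itemsep=0pt]
\item For every $X\in\Lcal$, some labeling satisfies all constraints and has
$\rd_w(\alpha_w)=Q_w(X)$ for all $w$.
\item For every labeling there is a set $\Lambda\subseteq\Lcal$ of size at most
$16/\eta$ such that
\[
\Pr_{e=(w,x)}\bigl[e\text{ is satisfied and }\rd_w(\alpha_w)\notin Q_w(\Lambda)\bigr]\le\eta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi$ be an $M^2\times M^2$ matrix over $\F_p$ with kernel $\Lcal$. Let
$\widetilde\Phi(\rho,y)$ be its multilinear extension, where $\rho$ and $y$ each
consist of $2m$ variables. Write $y^{j\to b}$ for $y$ with its $j$-th coordinate
set to $b$. Consider tuples of polynomials $(F,S_1,\dots,S_{2m},J)$ over $\F$, and
the following identities, in which $1\le j\le2m$ and $S_0:=0$:
\begin{equation}\label{eq:ids}
\begin{aligned}
F(y)&=(1-y_j)F(y^{j\to0})+y_jF(y^{j\to1}), & F(y)^p&=F(y^{(p)}),\\
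S_{j-1}(\rho,y)&=S_j(\rho,y^{j\to0})+S_j(\rho,y^{j\to1}), &
S_{2m}(\rho,y)&=\widetilde\Phi(\rho,y)F(y),\\
J(c_1,\bar y_1,\dots,c_\kappa,\bar y_\kappa)&=\textstyle\sum_{i=1}^\kappa c_iF(\bar y_i).
\end{aligned}
\end{equation}
The first line says that $F$ is multilinear with coefficients in $\F_p$, that is,
$F=F_X$ for some $X\in\F_p^{M\times M}$. The second line determines the $S_j$ as
partial sums, and it then says that
$\sum_{b\in\{0,1\}^{2m}}\widetilde\Phi(\rho,b)F(b)$ is the zero polynomial. This
is equivalent to $X\in\Lcal$. So the solutions of \eqref{eq:ids} correspond to the
matrices $X\in\Lcal$, and they have degree at most $6m$. In a solution, the value
of any query on $X$ is a single value of $J$.

Put $\ell=1+\max\{4m,\kappa(2m+1)\}$ and $d=8m+1$, and fix $2m+2$ distinct field
elements. A polynomial $G$ in $\ell$ variables defines a tuple: set its first
variable to each of these elements in turn, and set unused variables to zero. By
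interpolation, the solution for $X\in\Lcal$ comes from a polynomial $G_X$ of
degree at most $d$.

\emph{The game.} Let $Q\in\Qcal$, and let $\zeta$ assign values in $\F$ to all
variables in \eqref{eq:ids}. To check \eqref{eq:ids} at $\zeta$ and to answer $Q$,
one needs the values of $G$ at $t=O(r+\kappa+m)$ points. Let $\psi:\F\to\F^\ell$
be the curve of degree less than $t$ that passes through these points at fixed
distinct parameters $\tau_1,\dots,\tau_t$.

A left question is a tuple $w=(Q,\zeta,h_1,h_2)$ with $h_1,h_2\in\F^\ell$. It
defines
\[
\Gamma_w(\tau,s_1,s_2)=\psi(\tau)+s_1h_1+s_2h_2 .
\]
Let $V$ be the space of polynomials $R(\tau,s_1,s_2)$ over $\F$ of degree at most
$dt$ in $\tau$ and total degree at most $d$ in $s_1,s_2$. We read $R(\tau_i,0,0)$
as the claimed value of $G$ at $\psi(\tau_i)$, and we let $\rd_w(R)$ be the
claimed answer to $Q$. Let $V_w$ consist of those $R$ whose claimed values satisfy
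\eqref{eq:ids} at $\zeta$ and which have $\rd_w(R)\in Q(\Lcal)$. All these
conditions are $\F_p$-linear.

The right questions are the points of $\F^\ell$. For each $w$ and each
$\xi\in\F^3$ there is a constraint $e=(w,\Gamma_w(\xi))$ with $\pi_e(R)=R(\xi)$.
The size bounds follow. For (i), take $\alpha_w=G_X\circ\Gamma_w$ and
$\beta_x=G_X(x)$.

\emph{Soundness.} Apply Lemma~\ref{lem:ldt} to $\beta$ with $\delta=\eta/2$, and
let $\Gcal$ be the resulting list. Let $\Lambda$ be the set of matrices that
correspond to those $G\in\Gcal$ whose tuples satisfy \eqref{eq:ids}. Choose
$(w,\xi)$ uniformly, with $\xi=(\tau,s_1,s_2)$ and $x=\Gamma_w(\xi)$. We exclude
three events.
\begin{itemize}[itemsep=0pt]
\item \emph{The constraint is satisfied, but $\beta_x\ne G(x)$ for all
$G\in\Gcal$.} Fix $Q$, $\zeta$, $\tau$ and $s_2\ne0$. Then
$(b,h)=(\psi(\tau)+s_2h_2,h_1)$ is a bijective function of $(h_1,h_2)$, and
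$P_{b,h}(s)=\alpha_w(\tau,s,s_2)$ has degree at most $d$. Allowing for $s_2=0$ and
$h_1=0$, this event has probability at most $\eta/2+2/|\F|$.
\item \emph{Some $G\in\Gcal$ has $G\circ\Gamma_w\ne\alpha_w$, but the two agree at
$\xi$.} This has probability at most $|\Gcal|\,d(t+1)/|\F|$.
\item \emph{Some $G\in\Gcal$ violates an identity in \eqref{eq:ids}, but satisfies
all of them at $\zeta$.} The identities have degree at most $3d$, so this has
probability at most $3d\,|\Gcal|/|\F|$.
\end{itemize}
For large $C$ these probabilities add up to at most $\eta$. Outside these events,
a satisfied constraint has $\alpha_w=G\circ\Gamma_w$ for some $G\in\Gcal$. Since
$\alpha_w\in V_w$, this $G$ satisfies \eqref{eq:ids} at $\zeta$, and hence
identically. Therefore $\rd_w(\alpha_w)\in Q(\Lambda)$.
\end{proof}

\subsection{Testing the game with one center and two leaves}\label{sub:test}

The following counting lemma is used in both reductions.

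\begin{lemma}[Counting]\label{lem:count}
Let $Y,Y'$ be $\F_p$-vector spaces, and let $Z$ be a subspace of $Y\times Y'$. Let
$\nu$ be a distribution on $Y^\vee\times Y'^\vee$, and put
$\widehat\nu(\alpha,\beta)=\E_{(g,g')\sim\nu}\omega^{g(\alpha)+g'(\beta)}$. Let
$A,B,C$ be $\{0,1\}$-valued functions on $Y^\vee\times Y'^\vee$, $Y^\vee$ and
$Y'^\vee$ respectively. Suppose that $A(f,f')B(f+g)C(f'+g')=0$ for all $f,f'$ and
all $(g,g')$ in the support of $\nu$. Then
\[
\Bigl(\E_{f,f'}A(f,f')B(f)C(f')\Bigr)^4\le
\sum_{\alpha,\beta}|\widehat B(\alpha)|^2\,|\widehat C(\beta)|^2\,
\bigl|\widehat\nu(\alpha,\beta)-\ind_Z(\alpha,\beta)\bigr|^2 .
\]
\end{lemma}

\begin{proof}
Put $P(f,f')=B(f)C(f')$ and $A'=AP$. Let $T_\nu$ average a function over shifts
drawn from $\nu$. Let $T_Z$ average it over shifts in the annihilator of $Z$.
These operators multiply Fourier coefficients by $\widehat\nu$ and by $\ind_Z$.
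The operator $T_Z$ is an orthogonal projection that preserves means and
nonnegativity. Since $A\ge A'\ge0$ and $P\ge A'$,
\[
\langle A,T_ZP\rangle\ge\langle A',T_ZA'\rangle=\|T_ZA'\|_2^2\ge(\E A')^2 .
\]
By hypothesis $\langle A,T_\nu P\rangle=0$. As $\|A\|_2\le1$, Cauchy--Schwarz
gives $(\E A')^2\le\|(T_Z-T_\nu)P\|_2$. Now square and apply Parseval's identity.
\end{proof}

We next show that a matrix of high rank keeps high rank on a small random
subspace.

\begin{lemma}[Random restriction]\label{lem:window}
Let $X\in\F_3^{M\times M}$ be symmetric of rank at least $k$, and let
$z,z'\in\F^m$ be uniform. With probability at least $1-2\cdot3^km/|\F|$, the
bilinear form $X$ has rank at least $k$ on $U_{z'}\times U_z$.
\end{lemma}

\begin{proof}
Let $Y\subseteq\F_3^M$ be a $k$-dimensional subspace with $Y\cap\ker X=0$. Except
with probability $3^km/|\F|$, we have $u(z)^\top Xy\ne0$ for all nonzero $y\in Y$.
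In that case $a(\mu,z)^\top Xy=\Tr(\mu\,u(z)^\top Xy)$ is nonzero for some $\mu$,
so $X$ has rank $k$ on $U_z\times Y$. By symmetry of $X$, the space $U_z$ then has
a $k$-dimensional subspace $Y'$ with $Y'\cap\ker X=0$. Repeat the argument with
$Y'$ and $z'$.
\end{proof}

We now fix the game. Take $p=3$, and let $\Lcal$ come from Lemma~\ref{lem:rank}.
Since $k\ge\log^2n$ and $n$ is large, we have $m\le k$. Let $\lambda=C'k$ for a
large constant $C'$. For each pair $z,z'\in\F^m$, form the request for the
$9\lambda$ values
\[
F_X\bigl(z_1^{(3^i)},z_2\bigr),\qquad z_1,z_2\in\{\mathbf 0,z,z'\},\quad0\le i<\lambda .
\]
Apply Lemma~\ref{lem:read} with $\kappa=1$ and $\eta=3^{-k}$. This gives
\begin{equation}\label{eq:size3}
\log|E|=O(km),\qquad\log|V|=O(k^2m^3).
\end{equation}
By \eqref{eq:trace}, for every $X$ over $\F_3$,
\[
a(\mu_1,z_1)^\top X\,a(\mu_2,z_2)
=\Tr\Bigl(\mu_2\sum_{i<\lambda}\mu_1^{3^i}F_X\bigl(z_1^{(3^i)},z_2\bigr)\Bigr).
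\]
So $Q_w(X)$ determines the restriction of $X$ to $W_w:=U_{\mathbf 0}+U_z+U_{z'}$.
Since $\rd_w$ takes values in $Q_w(\Lcal)$, every label $\alpha\in V_w$ defines a
symmetric bilinear form $X_\alpha$ on $W_w$, which depends linearly on $\alpha$.

A \emph{shift} of a constraint $e=(w,x)$ is a pair
$(g,g')\in V_w^\vee\times\F^\vee$ such that, for some $a\in W_w$,
\begin{equation}\label{eq:shift}
g(\alpha)=X_\alpha(u_0,u_0)+X_\alpha(a,a)-g'(\pi_e(\alpha))
\qquad\text{for all }\alpha\in V_w .
\end{equation}

\begin{lemma}[The test]\label{lem:test}
This game has the following properties.
\begin{itemize}[itemsep=0pt]
\item (YES) Some labeling has $g(\alpha_w)+g'(\beta_x)\ne0$ for every constraint
$e=(w,x)$ and every shift $(g,g')$ of $e$.
\item (NO) Let $A_e,B_w,C_x$ be $\{0,1\}$-valued functions on
$V_w^\vee\times\F^\vee$, $V_w^\vee$ and $\F^\vee$. Suppose that
$A_e(f,f')B_w(f+g)C_x(f'+g')=0$ for all $e=(w,x)$, all $f,f'$ and all shifts
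$(g,g')$ of $e$. Then
\[
\E_{e,f,f'}A_e(f,f')B_w(f)C_x(f')\le3^{(1-k)/4}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
In the YES case, use the labeling of Lemma~\ref{lem:read}(i) for $X=vv^\top$. Then
$g(\alpha_w)+g'(\beta_x)=1+\langle v,a\rangle^2$, which is $1$ or $2$.

In the NO case, let $\nu_e$ be the distribution of $(g,g')$ in \eqref{eq:shift}
when $g'$ and $a$ are uniform and independent. Then
\[
\widehat\nu_e(\alpha,\beta)=\ind[\pi_e(\alpha)=\beta]\cdot
\omega^{X_\alpha(u_0,u_0)}\E_{a\in W_w}\omega^{X_\alpha(a,a)} .
\]
Diagonalizing $X_\alpha$ shows that the last factor has squared modulus
$3^{-\rank X_\alpha}$. Let
$Z_e=\{(\alpha,\beta):\pi_e(\alpha)=\beta,\ X_\alpha=0\}$. This is a subspace on
which $\widehat\nu_e=1$. Hence
\[
|\widehat\nu_e(\alpha,\beta)-\ind_{Z_e}(\alpha,\beta)|^2
\le3^{-k}+\ind[\pi_e(\alpha)=\beta\text{ and }0<\rank X_\alpha<k].
\]
Form a random labeling by sampling each $\alpha_w$ from $B_w$ and each $\beta_x$
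from $C_x$, all independently. By Lemma~\ref{lem:count} and Jensen's inequality,
\begin{equation}\label{eq:decode}
\Bigl(\E_{e,f,f'}A_eB_wC_x\Bigr)^4\le3^{-k}
+\Pr\bigl[e\text{ is satisfied and }0<\rank X_{\alpha_w}<k\bigr].
\end{equation}

Fix any labeling, and let $\Lambda$ be as in Lemma~\ref{lem:read}(ii). Except with
probability $3^{-k}$, a satisfied constraint has $X_{\alpha_w}=X|_{W_w}$ for some
$X\in\Lambda$. If $X_{\alpha_w}\ne0$ then $X\ne0$, so $\rank X>k$. By
Lemma~\ref{lem:window}, the probability that some nonzero $X\in\Lambda$ has rank
less than $k$ on $W_w$ is at most $16\cdot3^k\cdot2\cdot3^km/|\F|\le3^{-k}$. So the
right side of \eqref{eq:decode} is at most $3^{1-k}$.
\end{proof}

\subsection{Finding all three roles in one independent set}\label{sub:slots}

We use the cap set theorem of Ellenberg and Gijswijt \cite{EG17} in a counting
form. This form is known (see \cite{FL17}), and a short derivation appears in
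Appendix~\ref{app:lemmas}.

\begin{lemma}[Many lines]\label{lem:cap}
There is a constant $C_1\ge1$ such that every set $S\subseteq\F_3^D$ of density
$\theta$ satisfies $\Pr[c^1,c^2,c^3\in S]\ge(\theta/2)^{C_1}$. Here
$(c^1,c^2,c^3)$ is uniform subject to $c^1+c^2+c^3=0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $\Omega=E\times V^\vee\times\F^\vee$. In a triple $(e,f,f')\in\Omega$ with
$e=(w,x)$, we regard $f$ as a functional on $V_w$ by restriction. A uniform
$f\in V^\vee$ restricts to a uniform element of $V_w^\vee$.

\emph{The hypergraph.} The vertices are the pairs
$\mathsf v=(o,c)\in\Omega^k\times(\F_3^2)^k$. Write $o_j=(e_j,f_j,f_j')$ with
$e_j=(w_j,x_j)$, and write $(c_j,c_j')$ for the $j$-th block of $c$. Let $\Wcal$
be the direct sum of one copy of $V_w^\vee$ for each pair $(j,w)$ and one copy of
$\F^\vee$ for each pair $(j,x)$, where $1\le j\le k$. Denote elements of these
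summands by $[j,w,f]$ and $[j,x,f']$. The \emph{formal sum} of a vertex is
\[
[\mathsf v]=[o,c]=\sum_{j=1}^k\bigl(c_j[j,w_j,f_j]+c_j'[j,x_j,f_j']\bigr)\in\Wcal .
\]
We list the triple $(\mathsf v_1,\mathsf v_2,\mathsf v_3)$ whenever
\begin{equation}\label{eq:edge}
[\mathsf v_1]+[\mathsf v_2]+[\mathsf v_3]+[j,w,g]+[j,x,g']=0
\end{equation}
for some $j$, some constraint $e=(w,x)$ and some shift $(g,g')$ of $e$. By
\eqref{eq:size3}, $N=(9|\Omega|)^k$ satisfies $k\le\log N=O(k^3m^3)$. The triples
can be listed in time $\poly(N)$.

\emph{Completeness.} Take the labeling from Lemma~\ref{lem:test}. Define a linear
map $\chi:\Wcal\to\F_3$ by $\chi([j,w,f])=f(\alpha_w)$ and
$\chi([j,x,f'])=f'(\beta_x)$, and color $\mathsf v$ by $\chi([\mathsf v])$. Three
equal colors sum to zero. So for a monochromatic listed triple, \eqref{eq:edge}
would give $g(\alpha_w)+g'(\beta_x)=0$, which Lemma~\ref{lem:test} rules out.

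\emph{Soundness.} Let $I$ be an independent set of density $\delta$ with at least
three vertices, and put $S=\{[\mathsf v]:\mathsf v\in I\}$. For $o\in\Omega^k$ let
$S_o=\{c:[o,c]\in S\}$. The average density of $S_o$ is at least $\delta$. By
Lemma~\ref{lem:cap} and Jensen's inequality,
\[
\Pr_{o,\ c^1+c^2+c^3=0}\bigl[[o,c^1],[o,c^2],[o,c^3]\in S\bigr]\ge(\delta/2)^{C_1}.
\]
Call a slot $j$ \emph{special} if the $j$-th blocks of $c^1,c^2,c^3$ are $(1,1)$,
$(-1,0)$ and $(0,-1)$, in this order. The slots are special independently, each
with probability $1/81$. So we can fix $c^1,c^2,c^3$ with a special slot $j$, and
then fix $o_i$ for all $i\ne j$, in such a way that
\begin{equation}\label{eq:fixed}
\Pr_{o_j}\bigl[[o,c^1],[o,c^2],[o,c^3]\in S\bigr]\ge(\delta/2)^{C_1}-(80/81)^k .
\end{equation}
Let $b_1,b_2,b_3\in\Wcal$ be the contributions of the slots other than $j$ to these
three formal sums. They are now fixed, and $b_1+b_2+b_3=0$. For $e=(w,x)$ define
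\begin{align*}
A_e(f,f')&=\ind\bigl[b_1+[j,w,f]+[j,x,f']\in S\bigr],\\
B_w(f)&=\ind\bigl[b_2-[j,w,f]\in S\bigr],\\
C_x(f')&=\ind\bigl[b_3-[j,x,f']\in S\bigr].
\end{align*}
The function $B_w$ does not depend on $x$, and $C_x$ does not depend on $w$. The
left side of \eqref{eq:fixed} equals $\E A_e(f,f')B_w(f)C_x(f')$.

Suppose that $A_e(f,f')B_w(f+g)C_x(f'+g')=1$ for some shift $(g,g')$ of $e$. Then
$S$ has three elements whose sum is $-[j,w,g]-[j,x,g']$. By \eqref{eq:edge}, $I$
would contain a listed triple, which is impossible. So Lemma~\ref{lem:test}
applies, and
\[
(\delta/2)^{C_1}\le3^{(1-k)/4}+(80/81)^k .
\]
Thus $\delta\le2^{-ck}$ for a constant $c>0$. Sets with fewer than three vertices
also obey this bound, because $N\ge9^k$.
\end{proof}

Theorem~\ref{thm:main} follows by choosing $k$; see Appendix~\ref{app:cor}.

\section{A $2^{\widetilde O(k^{3/2})}$ Construction with Eight Colors}\label{sec:eight}

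In this section we work over $\F_2$ and prove a more efficient reduction.

\begin{theorem}\label{thm:eight}
For all large $n$ and all $k\ge\log^2n$, a \textup{\textsc{3Sat}} instance of size
$n$ can be mapped deterministically, in time $\poly(N)$, to a $3$-uniform
hypergraph $H$ on $N$ vertices, where
\[
k\le\log N\le k^{3/2}\cdot O(\log n\log^2k)^4 ,
\]
with these properties:
\begin{itemize}[itemsep=0pt]
\item (YES) if the instance is satisfiable, $H$ is $8$-colorable;
\item (NO) otherwise, every independent set of $H$ has at most $2^{-k/5}N$
vertices.
\end{itemize}
\end{theorem}

\subsection{Replacing rank one by a choice between two subspaces}

Let $\Lcal$ come from Lemma~\ref{lem:rank} with $p=2$ and rank parameter $2k$.
Again $m\le k$. Let $\lambda=C'k$ for a large constant $C'$, and let
$\kappa=\lceil\sqrt\lambda\,\rceil$. For $\mu\in\F$ and $z,z'\in\F^m$, put
$a=a(\mu,z')$. By \eqref{eq:trace},
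\[
u(z)^\top Xa=\sum_{i<\lambda}\mu^{2^i}F_X\bigl(z,z'^{(2^i)}\bigr).
\]
Split this sum into $\kappa$ queries of width $\kappa$, padding with zero
coefficients. This square-root balancing is the one used in the Merlin--Arthur
protocol for inner product \cite{AW09}. The request indexed by $(\mu,z,z')$
consists of these queries together with $F_X(z,\mathbf 0)=u(z)^\top Xu_0$ and
$F_X(\mathbf 0,\mathbf 0)=u_0^\top Xu_0$. Apply Lemma~\ref{lem:read} with
$\eta=2^{-k}$. This gives
\begin{equation}\label{eq:size8}
\log|E|=O(k^{3/2}m),\qquad\log|V|=O(k^{3/2}m^4).
\end{equation}

Each label $\alpha\in V_w$ determines, linearly, claimed values of
$u_0^\top Xu_0\in\F_2$ and of $u(z)^\top X(a+iu_0)\in\F$ for $i\in\F_2$. Denote the
first by $\one(\alpha)$. Let $V_{w,i}\subseteq V_w$ be the subspace on which the
claimed value of $u(z)^\top X(a+iu_0)$ is zero.

\begin{lemma}[Two subspaces]\label{lem:switch}
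This game has the following properties.
\begin{itemize}[itemsep=0pt]
\item (YES) There are bits $i(w)$ and a labeling that satisfies all constraints,
such that $\alpha_w\in V_{w,i(w)}$ and $\one(\alpha_w)=1$ for all $w$.
\item (NO) For each $i\in\F_2$ and each labeling with $\alpha_w\in V_{w,i}$ for
all $w$,
\[
\Pr_e\bigl[e\text{ is satisfied and }\one(\alpha_w)=1\bigr]\le33\cdot2^{-k}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
In the YES case, use the labeling of Lemma~\ref{lem:read}(i) for $X=vv^\top$, and
put $i(w)=\langle v,a\rangle$. Then $X(a+i(w)u_0)=0$ and $u_0^\top Xu_0=1$.

In the NO case, fix a nonzero $X\in\Lcal$. Its row space $Y$ has dimension greater
than $2k$. For nonzero $y\in Y$ we have
$\langle y,a\rangle=\Tr(\mu\langle y,u(z')\rangle)$, so
\[
0\le\E_{\mu,z'}(-1)^{\langle y,a\rangle}=\Pr_{z'}[\langle y,u(z')\rangle=0]\le m/|\F| .
\]
Consequently
\[
\Pr[X(a+iu_0)=0]=\frac1{|Y|}\sum_{y\in Y}\E(-1)^{\langle y,a+iu_0\rangle}
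\le2^{-2k}+m/|\F| .
\]
If $X(a+iu_0)\ne0$, then $u(z)^\top X(a+iu_0)$ vanishes with probability at most
$m/|\F|$ over $z$. Altogether, $u(z)^\top X(a+iu_0)=0$ with probability at most
$2\cdot2^{-2k}$.

Now let $\Lambda$ be as in Lemma~\ref{lem:read}(ii). Except with probability
$2^{-k}$, a satisfied constraint has $\rd_w(\alpha_w)=Q_w(X)$ for some
$X\in\Lambda$. If $\one(\alpha_w)=1$, this $X$ is nonzero. Since
$\alpha_w\in V_{w,i}$, it satisfies $u(z)^\top X(a+iu_0)=0$. A union bound over
$\Lambda$ gives a total probability of at most $2^{-k}+16\cdot2^k\cdot2\cdot2^{-2k}$.
\end{proof}

\subsection{Letting every vertex play all three roles}

\begin{proof}[Proof of Theorem~\ref{thm:eight}]
\emph{The hypergraph.} A vertex consists of a constraint $e=(w,x)$, a pair
$f=(f_0,f_1)\in(V^\vee)^2$ and a pair $f'=(f_0',f_1')\in(\F^\vee)^2$. We regard
$f_i$ as a functional on $V_{w,i}$ by restriction. With this convention, call
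$(w,f)$ the \emph{left part} of the vertex and $(x,f')$ its \emph{right part}.

A shift of $e$ is a pair $(g,g')$ in which $g'=(g_0',g_1')\in(\F^\vee)^2$ is
arbitrary and $g=(g_0,g_1)$ is given by
\[
g_i(\alpha)=\one(\alpha)+g_i'(\pi_e(\alpha))\qquad(\alpha\in V_{w,i}).
\]
We list $(\mathsf v_1,\mathsf v_2,\mathsf v_3)$ whenever $\mathsf v_1=(e,f,f')$
and, for some shift $(g,g')$ of $e$, the left part of $\mathsf v_2$ is $(w,f+g)$
and the right part of $\mathsf v_3$ is $(x,f'+g')$. The number of vertices is
$N=|E|\,|V|^2|\F|^2$, so \eqref{eq:size8} gives the stated bounds on $N$. The
triples can be listed in time $\poly(N)$.

\emph{Completeness.} With the labeling from Lemma~\ref{lem:switch}, give the
vertex $(e,f,f')$ the color
\[
\bigl(f_{i(w)}(\alpha_w),\ f_0'(\beta_x),\ f_1'(\beta_x)\bigr)\in\F_2^3 .
\]
In a listed triple, $g_i(\alpha_w)+g_i'(\beta_x)=1$ for $i=i(w)$. If
$g_i(\alpha_w)=1$, then $\mathsf v_1$ and $\mathsf v_2$ differ in the first
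coordinate of their colors. Otherwise $g_i'(\beta_x)=1$, and $\mathsf v_1$ and
$\mathsf v_3$ differ in one of the last two.

\emph{Soundness.} Let $I$ be an independent set of density $\delta$ with at least
three vertices. For $f\in V_{w,0}^\vee\times V_{w,1}^\vee$ and $f'\in(\F^\vee)^2$,
define three indicator functions:
\begin{itemize}[itemsep=0pt]
\item $A_e(f,f')=1$ if $I$ has a vertex with constraint $e$ and parts $(w,f)$ and
$(x,f')$;
\item $B_w(f)=1$ if $I$ has a vertex with left part $(w,f)$;
\item $C_x(f')=1$ if $I$ has a vertex with right part $(x,f')$.
\end{itemize}
Then $A_e(f,f')B_w(f)C_x(f')=A_e(f,f')$, and its mean is at least $\delta$. Since
$I$ contains no listed triple, $A_e(f,f')B_w(f+g)C_x(f'+g')=0$ for every shift.

Apply Lemma~\ref{lem:count} with $Y=V_{w,0}\times V_{w,1}$ and $Y'=\F^2$. Take
$\nu_e$ uniform on the shifts of $e$, and let $Z_e$ be the subspace on which
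$\pi_e(\alpha^i)=\beta^i$ for both $i$. Then
$\widehat\nu_e=\ind_{Z_e}\cdot(-1)^{\one(\alpha^0)+\one(\alpha^1)}$, and so
\[
|\widehat\nu_e-\ind_{Z_e}|^2\le
4\sum_{i\in\F_2}\ind\bigl[\pi_e(\alpha^i)=\beta^i\text{ and }\one(\alpha^i)=1\bigr].
\]
Sample $(\alpha_w^0,\alpha_w^1)$ from $B_w$ and $(\beta_x^0,\beta_x^1)$ from $C_x$,
independently for all $w$ and $x$. For each $i$, the labeling
$(\alpha_w^i),(\beta_x^i)$ is of the kind considered in the NO case of
Lemma~\ref{lem:switch}. Averaging over $e$ and using Jensen's inequality gives
\[
\delta^4\le4\cdot2\cdot33\cdot2^{-k}.
\]
Hence $\delta\le2^{-k/5}$ for large $k$. Sets with fewer than three vertices also
obey this bound, because $N\ge2^k$.
\end{proof}

Theorem~\ref{thm:main8} is deduced in Appendix~\ref{app:cor}.

\begin{remark}[Toward two colors and graphs]
Our results do not cover $2$-colorable $3$-uniform hypergraphs or graphs. The
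first reduction uses the fact that three equal elements of $\F_3$ sum to zero, and
both reductions need two leaves in each edge. Both also run in quasi-polynomial
time, so they do not give NP-hardness under polynomial-time reductions.
\end{remark}

\begin{thebibliography}{GHHSV17}
\small

\bibitem[AGHP92]{AGHP92} N.~Alon, O.~Goldreich, J.~H\aa stad and R.~Peralta. Simple
constructions of almost $k$-wise independent random variables. \emph{Random
Structures Algorithms} 3(3), 1992.

\bibitem[ALMSS98]{ALMSS98} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan and M.~Szegedy.
Proof verification and the hardness of approximation problems. \emph{J. ACM}
45(3), 1998.

\bibitem[AS98]{AS98} S.~Arora and S.~Safra. Probabilistic checking of proofs: a
new characterization of NP. \emph{J. ACM} 45(1), 1998.

\bibitem[AS03]{AS03} S.~Arora and M.~Sudan. Improved low-degree testing and its
applications. \emph{Combinatorica} 23(3), 2003.

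\bibitem[AW09]{AW09} S.~Aaronson and A.~Wigderson. Algebrization: a new barrier in
complexity theory. \emph{ACM Trans. Comput. Theory} 1(1), 2009.

\bibitem[BKR26]{BKR26} A.~Bhangale, Krishna Priya KM and S.~Rubin-Toles. Hardness
of coloring 2-colorable 3-uniform hypergraphs with $\log^{\Omega(1)}n$ colors.
arXiv:2610.37869, 2026.

\bibitem[CLP17]{CLP17} E.~Croot, V.~Lev and P.~Pach. Progression-free sets in
$\mathbb Z_4^n$ are exponentially small. \emph{Ann. of Math.} 185(1), 2017.

\bibitem[DFKRS11]{DFKRS11} I.~Dinur, E.~Fischer, G.~Kindler, R.~Raz and S.~Safra.
PCP characterizations of NP: toward a polynomially-small error-probability.
\emph{Comput. Complexity} 20(3), 2011.

\bibitem[DG15]{DG15} I.~Dinur and V.~Guruswami. PCPs via the low-degree long code
and hardness for constrained hypergraph coloring. \emph{Israel J. Math.} 209,
2015.

\bibitem[DGKR05]{DGKR05} I.~Dinur, V.~Guruswami, S.~Khot and O.~Regev. A new
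multilayered PCP and the hardness of hypergraph vertex cover. \emph{SIAM J.
Comput.} 34(5), 2005.

\bibitem[DH13]{DH13} I.~Dinur and P.~Harsha. Composition of low-error 2-query PCPs
using decodable PCPs. \emph{SIAM J. Comput.} 42(6), 2013.

\bibitem[DRS05]{DRS05} I.~Dinur, O.~Regev and C.~Smyth. The hardness of 3-uniform
hypergraph coloring. \emph{Combinatorica} 25(5), 2005.

\bibitem[EG17]{EG17} J.~Ellenberg and D.~Gijswijt. On large subsets of $\F_q^n$
with no three-term arithmetic progression. \emph{Ann. of Math.} 185(1), 2017.

\bibitem[FL17]{FL17} J.~Fox and L.~M.~Lov\'asz. A tight bound for Green's
arithmetic triangle removal lemma in vector spaces. \emph{Adv. Math.} 321, 2017.

\bibitem[GHHSV17]{GHHSV17} V.~Guruswami, P.~Harsha, J.~H\aa stad, S.~Srinivasan and
G.~Varma. Super-polylogarithmic hypergraph coloring hardness via low-degree long
codes. \emph{SIAM J. Comput.} 46(1), 2017.

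\bibitem[GHS02]{GHS02} V.~Guruswami, J.~H\aa stad and M.~Sudan. Hardness of
approximate hypergraph coloring. \emph{SIAM J. Comput.} 31(6), 2002.

\bibitem[GRT26]{GRT26} V.~Guruswami, X.~Ren and S.~Tang. Strong inapproximability
for a promise rank problem. arXiv:2605.11545, 2026.

\bibitem[H\aa s01]{Has01} J.~H\aa stad. Some optimal inapproximability results.
\emph{J. ACM} 48(4), 2001.

\bibitem[HKSS24]{HKSS24} P.~Harsha, M.~Kumar, R.~Saptharishi and M.~Sudan. An
improved line-point low-degree test. FOCS 2024; arXiv:2311.12752.

\bibitem[Hua15]{Hua15} S.~Huang. $2^{(\log N)^{1/10-o(1)}}$ hardness for hypergraph
coloring. arXiv:1504.03923, 2015.

\bibitem[Kho02]{Kho02} S.~Khot. Hardness results for coloring 3-colorable
3-uniform hypergraphs. FOCS 2002.

\bibitem[KNS01]{KNS01} M.~Krivelevich, R.~Nathaniel and B.~Sudakov. Approximating
coloring and maximum independent sets in 3-uniform hypergraphs. \emph{J.
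Algorithms} 41(1), 2001.

\bibitem[KS17]{KS17} S.~Khot and R.~Saket. Hardness of coloring 2-colorable
12-uniform hypergraphs with $2^{(\log n)^{\Omega(1)}}$ colors. \emph{SIAM J.
Comput.} 46(1), 2017.

\bibitem[LFKN92]{LFKN92} C.~Lund, L.~Fortnow, H.~Karloff and N.~Nisan. Algebraic
methods for interactive proof systems. \emph{J. ACM} 39(4), 1992.

\bibitem[Ope26]{Ope26} OpenAI. Hardness of finding large independent sets in
three-colorable graphs. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Raz98]{Raz98} R.~Raz. A parallel repetition theorem. \emph{SIAM J.
Comput.} 27(3), 1998.

\bibitem[Var15]{Var15} G.~Varma. Reducing uniformity in Khot--Saket hypergraph
coloring hardness reductions. \emph{Chicago J. Theoret. Comput. Sci.}, 2015;
arXiv:1408.0262.

\end{thebibliography}

\appendix

\section{Proof of the Inapproximability Statements}\label{app:cor}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:main8}]
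Let $\theta=3$ for Theorem~\ref{thm:main} and $\theta=3/2$ for
Theorem~\ref{thm:main8}. By Theorems~\ref{thm:three} and~\ref{thm:eight}, in both
cases
\[
k\le\log N\le k^\theta\cdot O(\log n\log^2k)^4 ,
\]
and independent sets in the NO case have density at most $2^{-ck}$ for a constant
$c>0$. So it suffices to choose $k$ with $\log\gamma=o(k)$ and to bound the running
time.

For (a), we may assume $\epsilon<1/\theta$. Take $k=\lceil(\log n)^B\rceil$ for a
constant $B\ge2$. Then $\log N=O((\log n)^{\theta B+8})$. If $B$ is large enough,
$(\theta B+8)(1/\theta-\epsilon)<B$, and so $(\log N)^{1/\theta-\epsilon}=o(k)$. A
polynomial-time distinguisher would then decide \textsc{3Sat} in time
$\poly(N)=2^{\log^{O(1)}n}$.

For (b), fix any $\beta>0$ and take $k=\lceil n^\beta\rceil$. Then
$\log N=O(k^\theta\log^{12}n)$, which gives $(\log N)^{1/\theta}=O(k\log^8n)$. Also
$\log\log N\ge\beta\log n$. Hence $(\log N)^{1/\theta}/(\log\log N)^9=o(k)$. A
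polynomial-time distinguisher would decide \textsc{3Sat} in time
$2^{O(n^{4\beta})}$. Since $\beta$ is arbitrary, this would give
$\mathsf{NP}\subseteq\bigcap_{\delta>0}\mathsf{DTIME}(2^{n^\delta})$.
\end{proof}

\section{Proof of Lemmas Derived from \cite{HKSS24} and \cite{EG17}}\label{app:lemmas}

The multivariate low-degree test of \cite{HKSS24} states the following, for an
absolute constant $\tau>0$ and every finite field $\F$. Let
$\epsilon>\epsilon_0>(d/|\F|)^\tau$ and $\beta:\F^\ell\to\F$. Suppose that each
line carries a polynomial of degree at most $d$, and that $\beta$ agrees with the
polynomial of a random line at a random point of that line with probability at
least $\epsilon$. Then $\beta$ agrees with some polynomial of total degree at most
$d$ on at least an $\epsilon-\epsilon_0$ fraction of $\F^\ell$.

\begin{proof}[Proof of Lemma~\ref{lem:ldt}]
Let $\Gcal$ be the set of polynomials of degree at most $d$ that agree with
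$\beta$ on at least a $\delta/4$ fraction of the points. If it had
$L=\lceil8/\delta\rceil$ members, inclusion--exclusion would give
$1\ge L\delta/4-\binom L2d/|\F|>1$. So $|\Gcal|\le8/\delta$.

Call a point $x$ \emph{explained} if $\beta(x)=G(x)$ for some $G\in\Gcal$. Let
$\beta'(x)=x_1^{d+1}$ at explained points, and $\beta'(x)=\beta(x)$ elsewhere.
Suppose that the probability in the lemma exceeds $\delta$. Then the polynomials
$P_{b,h}$ agree with $\beta'$ with probability more than $\delta$. The same is
true if each line carries its best-fitting polynomial. By the test with
$\epsilon=\delta$ and $\epsilon_0=\delta/2$, some $G$ of degree at most $d$ agrees
with $\beta'$ on at least a $\delta/2$ fraction of the points.

This $G$ agrees with $x_1^{d+1}$ on at most a $(d+1)/|\F|\le\delta/4$ fraction. So
it agrees with $\beta$ on a set of unexplained points of density at least
$\delta/4$. But then $G\in\Gcal$, and those points are explained, a contradiction.
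\end{proof}

Ellenberg and Gijswijt \cite{EG17} proved that a subset of $\F_3^n$ containing no
three distinct points with sum zero has size $O(2.756^n)$.

\begin{proof}[Proof of Lemma~\ref{lem:cap}]
We use Varnavides' averaging argument. Assume $\theta>0$. By the bound above, there
is an $n$ with $3^n\le(2/\theta)^{O(1)}$ such that every subset of $\F_3^n$ of
density at least $\theta/2$ contains three distinct points with sum zero.

Let $\phi:\F_3^n\to\F_3^D$ be a uniformly random affine map. The expected density
of $\phi^{-1}(S)$ is $\theta$. So with probability at least $\theta/2$ its density
is at least $\theta/2$, and then it contains such a triple. There are at most
$9^n$ such triples, and $\phi$ maps each of them to a uniformly random triple with
sum zero. Therefore
\[
\Pr[c^1,c^2,c^3\in S]\ge9^{-n}\cdot\theta/2\ge(\theta/2)^{C_1}
\]
for an absolute constant $C_1$.
\end{proof}

\end{document}
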